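\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\X}{\mathbb X}\newcommand{\Y}{\mathbb Y}
\newcommand{\FF}{\mathbb F}\newcommand{\EE}{\mathbb E}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Per}{\mathrm{Per}}\newcommand{\Po}{\mathrm{Po}}
\newcommand{\cG}{\mathcal G}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}\newcommand{\cE}{\mathcal E}

\begin{document}
\title{Monodromy and short cycles of a Markoff automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

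\begin{abstract}
We prove an open image theorem for the periodic points of an arbitrary
pseudo-Anosov automorphism $g$ of the surfaces
\[
\X_\kappa:\ x^2+y^2+z^2=xyz+2+\kappa .
\]
In all large periods, their Galois group over $\overline\Q(\kappa)$ contains
the commutator subgroup of the largest group that the symmetries of $g$ allow.
In particular the dynatomic curves of large period have no components besides
those forced by symmetry. We deduce a Poisson law for the cycles of $g$ modulo
$p$, and we establish for short cycles the dichotomy that Cerbu, Gunther, Magee
and Peilen found numerically for the longest one. For almost all $p$ and
$\kappa$, the number of cycles of length at most $c\log p$ has order $\log p$
if $g$ is ambiguous, and order $\log\log p$ if it is not.
\end{abstract}
\maketitle

\section{Introduction}

The cubic surfaces
\[
\X_\kappa:\ x^2+y^2+z^2=xyz+2+\kappa
\]
are the relative character varieties of the once-punctured torus. They carry an
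action of $\PGL_2(\Z)\ltimes N$, where the first factor comes from the mapping
class group and $N$ is the group of even sign changes. Write
$\Y_\kappa(\FF_p)=\X_\kappa(\FF_p)/N$. A good deal is known about the action of
the whole group modulo $p$. For $\kappa=-2$ it is transitive on nonzero points
when $p$ is large \cite{BGS,Chen}, and for almost all $p$ it induces at least
the alternating group on their $N$-orbits \cite{MP}.

Much less is known about a single pseudo-Anosov element, that is, a hyperbolic
$g\in\PGL_2(\Z)$. Cerbu, Gunther, Magee and Peilen \cite{CGMP} proved that $g$
has a cycle of length $\gg\log p$, and observed that it need not behave like a
random permutation. As in \cite{CGMP,Sarnak}, call $g$ \emph{ambiguous} if a
matrix of determinant $-1$ conjugates it to $g^{-1}$. They conjectured that the
longest cycle on $\Y_{-2}(\FF_p)$ has order $p$ for ambiguous $g$ and order
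$p^2$ otherwise. Roberts and Vivaldi \cite{RV} had proposed that a reversible
map should be modelled by a product of two random involutions. Behind both
predictions lies the following question.

\begin{problem}
Do the symmetries of $g$ account for all the structure of its cycles?
\end{problem}

We answer the algebraic form of this question, up to abelianization and
finitely many periods. Let $\overline E$ be the group of elements of
$\PGL_2(\Z)$ that conjugate $g$ to $g^{\pm1}$. It is infinite cyclic or
infinite dihedral. Put $G=\overline E\ltimes N$. Regard $\kappa$ as a variable,
and let $\Per$ be the set of periodic points of $g$ over an algebraic closure
of $\overline\Q(\kappa)$. The absolute Galois group of $\overline\Q(\kappa)$
induces a group $\Gamma$ of permutations of $\Per$, commuting with $G$.

For $H\le G$ let $\Omega_H\subset\Per$ be the finite set of points with
stabilizer exactly $H$. The group $C_H=N_G(H)/H$ acts freely on it, say with
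$r_H$ orbits. The group of all permutations of $\Per$ commuting with $G$ is
\[
\prod_H A_H,\qquad A_H=C_H\wr S_{r_H},
\]
where $H$ runs over the stabilizers up to conjugacy. We write $A_H'$ for the
commutator subgroup. Our main result is the following.

\begin{thm}\label{thm:main}
For every hyperbolic $g\in\PGL_2(\Z)$ there is $n_0$ such that
\[
\Gamma\ \supseteq\prod_{[G:H]\ge n_0}A_H' .
\]
\end{thm}

The number $r_H$ grows exponentially with $[G:H]$. The theorem says in
particular that each $\Omega_H$ of large index is the generic fibre of an
irreducible curve. For $z^2+c$ the Galois groups of periodic points were found
by Bousch \cite{Bousch}; see also Morton \cite{Morton}. Our curves make up the
character varieties of the cyclic covers of a punctured torus bundle,
restricted to the fibre. Character varieties of such bundles are studied in
\cite{BP,TY}.

Now we turn to finite fields. The first consequence is a dichotomy.

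\begin{thm}\label{thm:dichotomy}
Let $g$ be hyperbolic. There are $c,c'>0$ and a set of primes $p$ of density
one such that the following holds for all but $o(p)$ values of
$\kappa\in\FF_p$. The number of cycles of $g$ of length at most $c\log p$, on
either $\X_\kappa(\FF_p)$ or $\Y_\kappa(\FF_p)$, is
\[
\asymp\begin{cases}\log p&\text{if $g$ is ambiguous,}\\
\log\log p&\text{otherwise.}\end{cases}
\]
In the first case the permutation induced by $g$ has order at least $p^{c'}$.
\end{thm}

We can also identify the limit law. Every hyperbolic element is a power of one
that generates its own centralizer, so we state it for those. If such a $g$ is
conjugate to $g^{-1}$, write $g=\sigma_1\sigma_0$ with $\sigma_i$ involutions.
Let $\nu_i$ be $0$, $2$ or $3$ according as $\sigma_i$ is conjugate to
\[
\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
\begin{pmatrix}0&1\\1&0\end{pmatrix}\qquad\text{or}\qquad
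\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
\]
Put $\mu_m=\nu_0\nu_1/4$ for odd $m$ and $\mu_m=(\nu_0^2+\nu_1^2)/8$ for even
$m$. These all vanish precisely when $g$ is not ambiguous. Let $\Po(\mu)$
denote a Poisson variable of mean $\mu$.

\begin{thm}\label{thm:poisson}
Suppose $g$ generates its centralizer. Let $c_m$ be the number of its
$m$-cycles on $\Y_\kappa(\FF_p)$, with $\kappa$ uniform in $\FF_p$. Fix
$m_1\ge m_0$ with $m_0$ sufficiently large. As $p\to\infty$, the law of
$(c_m)_{m_0\le m\le m_1}$ is within total variation distance $e^{-m_0}+o(1)$ of
the law given by
\[
c_m=\begin{cases}\Po(1/m)&\text{if $g$ is not conjugate to $g^{-1}$,}\\
2\,\Po\big(\tfrac1{2m}\big)+\Po(\mu_m)&\text{if it is,}\end{cases}
\]
with all the Poisson variables independent.
\end{thm}

The first line is the law for a uniform permutation, and the $\mu_m$ are the
parameters predicted by the model of \cite[Theorem B]{RV}. We stress that
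$\kappa$ varies in our results. They do not decide the conjecture of
\cite{CGMP}, which concerns the longest cycle on the single surface $\X_{-2}$.

As in \cite{CGMP} we deform from the Cayley cubic $\X_2$, where periodic points
are torsion points of a torus. We show that a small loop around $\kappa=2$
switches an orbit to the other side of a singular point at each close approach.
Commutators of two loops isolate one approach. Conjugating by the cyclotomic
Galois action then gives enough moves to make $\Gamma$ highly transitive. The
local picture at a singular point is the one used for real parameters by
Damanik and Gorodetski \cite{DG}. Loops that change symbols of an itinerary go
back to Blanchard, Devaney and Keen \cite{BDK} in one variable.

\section{Periodic points and the Cayley cubic}

\subsection{Algebraic setup}

Implied constants depend only on $g$. Let $\Lambda=\Z^2$, and let $\cG_0$ be
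generated by the half-turns $\vartheta_\omega:x\mapsto2\omega-x$ with
$\omega\in\Lambda$. The map
\[
\iota(x_1,x_2)=\big(2\cos\pi x_1,\ 2\cos\pi x_2,\ 2\cos\pi(x_1+x_2)\big)
\]
identifies $\C^2/\cG_0$ with $\X_2(\C)$. We label automorphisms by matrices so
that $\iota$ is equivariant \cite[\S3.3]{CGMP}. Translations by $\Lambda$
induce $N$. Put $T=\R^2/2\Lambda$. The sphere $\Sigma=T/\pm1$ contains the four
singular points $\iota(\Lambda)$.

Let $Q$ be a primitive integral quadratic form vanishing on the eigenlines of
$g$, so $|Q|\ge1$ on $\Lambda\setminus0$. Put
\[
E=\{e\in\GL_2(\Z):Q\circ e=\pm Q\},\qquad \cG=E\ltimes\Lambda .
\]
Then $\overline E=E/\pm1$ and $G=\cG/\cG_0$. Let $\varepsilon$ generate the
centralizer of $g$ in $\overline E$. Fix a power $f\equiv1\pmod2$ of
$\varepsilon$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$; it commutes with
$N$. From now on we use real coordinates $(a,b)$ on the plane in which
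\[
f(a,b)=(\lambda a,\lambda^{-1}b),\qquad Q(a,b)=ab .
\]
We write $x=(x^a,x^b)$, and $|x|$ is the maximum norm.

\begin{lem}\label{lem:bounded}
Over a valued field, the coordinates of a periodic point on $\X_\kappa$ have
modulus at most $C_1\max(1,|\kappa|)^{C_2}$, with $C_1=1$ if the valuation is
non-archimedean. In particular the fixed scheme of $f^m$ is finite over
$\Z[\kappa]$ for each $m\ge1$.
\end{lem}

\begin{proof}
A power of $f$ is conjugate to a cyclically reduced word in the three Vieta
involutions. All three occur because $f$ is hyperbolic. Applying the letters in
turn gives a periodic sequence of triples. Let $R$ be the largest modulus of a
coordinate in it, and suppose $R$ is much larger than $\max(1,|\kappa|)$.

Some move keeps a coordinate of size $\asymp R$. Say it is
$(x,y,z)\mapsto(x',y,z)$ with $|z|\asymp R$. From $x+x'=yz$ we get $y=O(1)$.
From $xx'=y^2+z^2-2-\kappa$ we get $|x'|\asymp R$. The next move cannot change
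$y$, as $|x'z|\asymp R^2$. So it changes $z$ and keeps $x'$. Repeating this
through the word, we find that $y$ is never changed, a contradiction. In the
non-archimedean case the same argument works with equalities as soon as
$R>\max(1,|\kappa|)$. Finiteness follows from the valuative criterion.
\end{proof}

\subsection{Specialization to $\kappa=2$}

\begin{lem}\label{lem:chart}
There are holomorphic coordinates $(U,V,W)$ on $\C^3$ centred at $\iota(0)$,
and a nonzero constant multiple $t$ of $\kappa-2$, such that $t=W^2-UV$ and
\[
U\circ f=\lambda^2U(1+O(s)),\quad V\circ f=\lambda^{-2}V(1+O(s)),\quad
s=|U|+|V|+|W|.
\]
At $\iota(a,b)$ they equal $a^2,b^2,ab$ up to factors $1+O(|a|^2+|b|^2)$.
\end{lem}

\begin{proof}
Start with linear coordinates whose leading terms along $\iota$ are
$a^2,b^2,ab$. Then $Df=\mathrm{diag}(\lambda^2,\lambda^{-2},1)$, and a multiple
$t$ of $\kappa-2$ has quadratic part $W^2-UV$. The equations $U\circ f=U$ and
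$V\circ f=V$ define a smooth curve tangent to the $W$-axis. On it the
invariance of $t$ reads $(W\circ f-W)(2W+O(W^2))=0$, so it consists of fixed
points. Parametrize it so that $t=W^2$.

By the stable manifold theorem with parameters, the strong stable and unstable
curves of these fixed points sweep out two transverse holomorphic surfaces.
Straighten them to $U=0$ and $V=0$, with $W$ constant on each curve. The
formulas for $f$ follow. The function $t-W^2$ vanishes on both surfaces, so it
is $-UV$ times a unit, which we absorb into $U$. Finally $W\circ\iota$ is even
and vanishes on $ab=0$, and $UV=W^2$ along $\iota$. This gives the last claim.
\end{proof}

We move this chart to the other singular points by $N$. By
Lemma~\ref{lem:bounded}, each point of $\Per$ is a Puiseux series in $\kappa-2$
without a pole. It specializes to a periodic point of $\X_2$, hence to
$\iota(x)$ with $x\in\Q^2$. If $x\in\Lambda$, then Lemma~\ref{lem:chart} forces
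$U=V=0$, which leaves eight points. If $x\notin\Lambda$, then $\iota(x)$ is a
saddle, and it has a unique continuation in $\overline\Q[[\kappa-2]]^3$.

Call a point of $\Per$ \emph{regular} if its $G$-orbit is larger than that of
every point specializing into $\iota(\frac12\Lambda)$. All but finitely many
points are regular. We identify them with points of $\Sigma$, and represent
them by points of $T$ or $\Q^2$. The group $\mathrm{Gal}(\overline\Q/\Q)$ acts
on the coefficients of the series and normalizes $\Gamma$. By uniqueness of the
continuation, it acts on regular points through the cyclotomic character. Thus
\begin{equation}\label{eq:cyclo}
\text{for each $u\in\widehat\Z^\times$, the map $x\mapsto ux$ normalizes $\Gamma$.}
\end{equation}

\subsection{Stabilizers}\label{sec:stab}

Let $x\in\Q^2$ be regular. Its stabilizer $H_x$ in $\cG$ maps isomorphically to
its stabilizer $H$ in $G$, and embeds in $\overline E$. An element of $E$ of
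determinant $1$ that exchanges the axes has square $-1$, so it cannot be the
linear part of an element of $H_x$. Put $n=[G:H]$ and
\[
\Delta=\lambda_0^{\,n/(4[\overline E:\langle\varepsilon\rangle])},
\]
where $\lambda_0$ is the spectral radius of $\varepsilon$. There are two cases.

\emph{Cyclic case.} $H$ is generated by the image of $x\mapsto hx+v$, where $h$
expands the $a$-axis. Its fixed set in $\Sigma$ is the image of the two
\emph{cosets}
\[
\cC_\pm=\{x\in T:(1\mp h)x=v\}.
\]
We have $|\det(1\mp h)|\asymp\Delta$. We put $\cC_\pm^*=\cC_\mp$.

\emph{Dihedral case.} $H$ is generated by the images of two reflections
$\sigma,\tau\in\cG$. Their mirrors have equations $k_\sigma=c_\sigma$ and
$k_\tau=c_\tau$, with $k_\sigma,k_\tau$ primitive integral linear forms and
$c_\sigma,c_\tau\in\frac12\Z$. Fix the two generators of $H$. Each way of
lifting them to reflections gives a \emph{coset}
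\[
\cC=\{x\in T:k_\sigma(x)\equiv c_\sigma,\ k_\tau(x)\equiv c_\tau\pmod2\},
\]
and the images of these cover the fixed set. Replacing $c_\tau$ by $-c_\tau$
gives a coset $\cC^*$. Up to conjugation by $f$ there are finitely many
reflections in $E$. So after conjugating by a power of $f$, the primitive
vectors along the two mirrors have coordinates of sizes
\begin{equation}\label{eq:mirrors}
(\Delta^{1/2},\Delta^{-1/2})\quad\text{and}\quad(\Delta^{-1/2},\Delta^{1/2}).
\end{equation}
Hence $|\det(k_\sigma,k_\tau)|\asymp\Delta$.

In both cases $\cC$ is a translate of a subgroup of order $\asymp\Delta$. It is
killed by an integer $\ll\Delta$ and preserved by all $u\equiv1\pmod4$. Points
with a larger stabilizer have index at most $n/2$, so there are at most
$n^{O(1)}\Delta^{1/2}$ of them. Therefore every subgroup of either form, of
large index, is a stabilizer, and almost all points of each coset lie over
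$\Omega_H$.

\subsection{Background on lattice points}

Suppose a plane lattice has covolume $v$ and shortest vector of length $s$. A
convex set of area $A$ and diameter $\delta$ contains $A/v+O(\delta/s+1)$ of
its points. It contains $O(A/v)$ of them if they are not collinear. Also, a
rectangle centred at $0$ with sides parallel to the axes contains $O(A)$
nonzero points of $\Lambda$, as one sees by applying a power of $f$.

\begin{lem}\label{lem:equi}
Let $x\in T$ have order $M$. After replacing $x$ by some $f^jx$, the lattice
$L=\Z x+2\Lambda$ has shortest vector $\gg M^{-1/2}$. The number of generators
of $L/2\Lambda$ in a convex set of area $A$ and diameter $\delta$ is then
\[
\varphi(M)A/4+O\big(M^{o(1)}(\delta M^{1/2}+1)\big).
\]
\end{lem}

\begin{proof}
Under the flow $(e^sa,e^{-s}b)$, a primitive vector of $L$ is shorter than
$cM^{-1/2}$ on a bounded open interval of times. For small $c$, independent
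vectors give disjoint intervals, so these cannot cover $\R$. The count follows
by M\"obius inversion over the lattices $\Z dx+2\Lambda$ with $d\mid M$.
\end{proof}

\section{Monodromy near $\kappa=2$}

\subsection{Returns and flips}

Let $x\in\Q^2\setminus\Lambda$. We call each $\omega\in\Lambda$ a \emph{return}
of $x$. If $x-\omega=(a,b)$, its \emph{depth} is $d=|ab|>0$, its \emph{sign} is
that of $ab$, and its \emph{time} is $\log|b/a|/(2\log\lambda)$. For the
integer $j$ nearest this time, $|f^j(x-\omega)|\asymp\sqrt d$. So returns of
small depth record the close approaches of the orbit to the singular points.

Throughout, $r$ is small. Let $\omega\ne\omega'$ have depth at most $r$, with
$\omega$ not later than $\omega'$, and write $x-\omega'=(a',b')$. Then
$|a'b|\le r$. Expanding $q=|Q(\omega'-\omega)|=|(a-a')(b-b')|\ge1$ gives
\begin{equation}\label{eq:two}
|ab'|=q+O(r),\qquad |a'/a|\ll r/q,\qquad |b/b'|\ll r/q .
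\end{equation}
In particular the two times are far apart. Two further uses of \eqref{eq:two}
show that
\begin{equation}\label{eq:three}
q\gg1/r\quad\text{if a third return of depth $\le r$ lies between them.}
\end{equation}

Let $S$ be a set of returns of depth at most $r$. Cut it at some time, and list
it in order as $\dots,\omega_{-2},\omega_{-1}\mid\omega_1,\omega_2,\dots$. With
$x-\omega_i=(a_i,b_i)$, define the \emph{flip}
\begin{equation}\label{eq:flip}
x^S=x+2\Big(\sum_{i\ge1}(-1)^ia_i,\ \sum_{i\ge1}(-1)^ib_{-i}\Big).
\end{equation}
By \eqref{eq:two} each sum is dominated by its first term. Moving the cut past
$\omega_1$ replaces $x^S$ by $\vartheta_{\omega_1}x^S$, so $x^S$ is well
defined in $\Sigma$. It is the unique point whose $f$-orbit stays at bounded
distance from that of $x$ between $\omega_{-1}$ and $\omega_1$, from that of
$\vartheta_{\omega_1}x$ until $\omega_2$, then from that of
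$\vartheta_{\omega_1}\vartheta_{\omega_2}x$, and so on in both directions. The
construction is $\cG$-equivariant.

\begin{lem}\label{lem:flip}
\begin{enumerate}
\item The orbits of $x$ and $x^S$ in $\Sigma$ stay $O(\sqrt r)$ apart, so their
returns of small depth correspond. A return $\omega$ of depth $O(r)$ changes
sign exactly when $\omega\in S$. Its depth is multiplied by $1+O(r/q)$, where
$q=\min_{\omega'\in S\setminus\{\omega\}}|Q(\omega'-\omega)|$.
\item If the orbits of $x$ and $x'$ in $\Sigma$ stay $O(\sqrt r)$ apart, then
$x'=x^S$ for a set $S$ of returns of depth $O(r)$.
\item Flips compose by the rule $(x^S)^{S'}=x^{S\triangle S'}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), cut at the time in question and use \eqref{eq:two} and
\eqref{eq:flip}. For (2), choose $\theta_j\in\cG_0$ with
$|f^j(x'-\theta_jx)|\ll\sqrt r$. If $\theta_j^{-1}\theta_{j+1}\ne1$, it must be
a half-turn $\vartheta_\omega$ with $|f^j(x-\omega)|\ll\sqrt r$. Take for $S$
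the set of $\omega$ that occur an odd number of times. Part (3) follows from
(1) and (2) by comparing signs.
\end{proof}

\subsection{The action of a small loop}

Say $r$ is \emph{admissible} for $x$ if no return of $x$ has depth $d$ with
$|d/r-1|<r^{1/10}$. It is essential below that the required smallness of $r$
does not depend on the period.

\begin{prop}\label{prop:loop}
Let $r$ be sufficiently small in terms of $g$, and let $n\ge1$. There is
$F_r\in\Gamma$ with the following property. If $x$ is regular, $|Gx|\le n$, and
$r$ is admissible for $x$, then $F_rx=x^S$, where $S$ consists of all returns
of depth less than $r$.
\end{prop}

\begin{proof}
Let $t$ go from $0$ to $r^2$ along the real axis, once around $|t|=r^2$, and
back. Perturb the path very slightly to avoid the finitely many branch points
of the regular points with $|Gx|\le n$. Let $F_r$ be its monodromy. By
admissibility, every depth $d$ satisfies
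\begin{equation}\label{eq:gap}
|t+d^2|\gg r^{1/10}(|t|+d^2)
\end{equation}
along the path. Let $P_j$ be the continuation of $\iota(f^jx)$.

Put $\rho=r^{1/10}$. To each return $\omega$ of depth $d\le r^{1/2}$ attach its
\emph{passage}, the interval of integers $j$ with $|f^j(x-\omega)|\le\rho$.
Passages are disjoint. Call $j$ \emph{inner} if it is interior to a passage,
and \emph{outer} otherwise. For outer $j$, the distance $D_j$ from $f^jx$ to
$\Lambda$ is $\gg r^{1/4}$. Write
\[
P_j=\iota(f^jx+\xi_j)+\zeta_j\mathbf n_j,
\]
with $\mathbf n_j$ a unit normal to $\X_2$ at $\iota(f^jx)$. These are
holomorphic coordinates as long as $|\xi_j|/D_j$ and $|\zeta_j|/D_j^2$ are
small. We claim that along the whole path
\begin{equation}\label{eq:boot}
|\xi_j|\le r^{1/2},\ |\zeta_j|\le r\quad(j\text{ outer}),\qquad
|U_j|,|V_j|,|W_j|\le\rho\quad(j\text{ inner}),
\end{equation}
where $(U_j,V_j,W_j)$ are the coordinates of $P_j$ from Lemma~\ref{lem:chart}.
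By periodicity these are finitely many conditions, and they hold at the start.
So it suffices to assume them up to some point of the path and deduce strict
inequalities there.

\emph{Outer times.} The gradient of $t$ has size $\asymp D_j^2$, so
$\zeta_j\ll r^{3/2}$. For consecutive outer times this gives
\begin{equation}\label{eq:outer}
\xi_{j+1}=f\xi_j+O(r^{5/4}).
\end{equation}

\emph{Passages.} Number a passage $0,\dots,m$, and write
$f^j(x-\omega)=(a_j,b_j)$. Then $|b_0|\asymp|a_m|\asymp\rho$ and
$d=\lambda^{-m}|a_mb_0|$. By \eqref{eq:boot},
\[
V_0=b_0^2(1+O(\rho^2)),\qquad U_m=a_m^2(1+O(\rho^2)).
\]
Lemma~\ref{lem:chart} first gives the crude bounds
\[
V_j\ll\rho^2\lambda^{-j},\qquad U_j\ll\rho^2\lambda^{j-m},\qquad
W_j\ll|t|^{1/2}+\rho^2\lambda^{-m/2},
\]
which improve \eqref{eq:boot} at inner times. Using them in the lemma again, we
find
\[
U_jV_j=d^2\exp O(\rho^2+m|t|^{1/2}).
\]
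If $m|t|^{1/2}>\rho^2$, then $m\gg|t|^{-2/5}$, and the crude bounds show that
$d^2$ and $U_jV_j$ are both $O(\rho^2|t|)$. So in every case
\[
W_j^2=t+d^2+O\big(\rho^2(|t|+d^2)\big).
\]
By \eqref{eq:gap} and continuity,
\begin{equation}\label{eq:sqrt}
W_j=\sqrt{t+d^2}\,\big(1+O(r^{1/10})\big),
\end{equation}
where the root is continued from the initial value $Q(x-\omega)$. Treating
$d\ge2r$ and $d<2r$ separately, we also get
$W_j=Q(x-\omega)+O(\rho^2r^{1/2})$. On the other hand
\[
W_0=(a_0+\xi_0^a)\,b_0\,(1+O(\rho^2))+O(r^{3/2}).
\]
Hence $\xi^a_0\ll\rho r^{1/2}$, and in the same way $\xi^b_m\ll\rho r^{1/2}$.

Between passages, \eqref{eq:outer} contracts $\xi^b$ forwards and $\xi^a$
backwards. So $\xi_j\ll\rho r^{1/2}$ at all outer times. If there are no
passages, this follows from \eqref{eq:outer} and boundedness. This proves
\eqref{eq:boot}.

At the end of the path we reach a point whose orbit stays within $O(\rho)$ of
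that of $x$. By Lemma~\ref{lem:flip} it is $x^S$, where $S$ is the set of
returns that have changed sign. Those with $d>r^{1/2}$ have not, by
\eqref{eq:boot}. For the others, \eqref{eq:sqrt} shows that the sign changes
exactly when the loop encloses $-d^2$, that is, when $d<r$.
\end{proof}

\section{High transitivity}

In this section $H$ is a stabilizer of large index $n$, and $o(1)$ refers to
$n\to\infty$. Let $\cF$ be a union of at most $\sqrt n$ regular $G$-orbits,
each of size at most $n$. Let $\Gamma_\cF$ be its pointwise stabilizer in
$\Gamma$.

\begin{thm}\label{thm:trans}
The group $\Gamma_\cF$ is transitive on $\Omega_H\setminus\cF$.
\end{thm}

Call a point \emph{large} if its order in $T$ is at least $n^{10000}$. Only
$n^{O(1)}$ points are not large. All the orders $M$ that we meet are
$e^{O(n)}$, so $\varphi(M)\gg M/\log n$. Probabilities in $u$ refer to Haar
measure on $\widehat\Z^\times$.

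\subsection{Points of small order}

\begin{lem}\label{lem:small}
Every $\Gamma$-orbit in $\Omega_H$ contains a large point.
\end{lem}

\begin{proof}
Let $x$ have order $M<n^{10000}$. Its $f$-period in $T$ is $\asymp n$ and at
most $M^2$, so $\log M\asymp\log n$. By \eqref{eq:cyclo} we may replace $x$ by
$uf^jx$. By Lemma~\ref{lem:equi} we may then assume
$d=|Q(x)|\le M^{-1+o(1)}$.

We have $Q(x-\omega)\equiv Q(x)$ modulo $M^{-1}\Z$. So only $M^{o(1)}$ numbers
below $4d$ occur as depths. By the divisor bound, each is attained by
$M^{o(1)}$ $f$-orbits in $M^{-1}\Lambda$. Hence some $r\in[2d,3d]$ is
admissible, and $F_r$ flips at least one and at most $n^{o(1)}$ returns in each
period. Apply a power of $f$ to put time $0$ in the middle of the longest gap
between them. Then \eqref{eq:flip} gives
\[
0<|x^S-x|\le\exp(-n^{1-o(1)}).
\]
Both points are rational, so $x^S$ is large.
\end{proof}

\subsection{Flipping a single return}

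One loop cannot separate two returns of equal depth, and such ties do occur. We
break them by placing a second return next to the one we want to flip. Put
\[
\delta=n^{-100},\qquad\eta=n^{-1000}.
\]
By the prime number theorem for binary quadratic forms, there is $w\in\Lambda$
such that $\ell=|Q(w)|\asymp n^5$ is prime. Replacing $w$ by $\pm f^jw$, we may
assume $0<w^a\asymp\eta$. Define
\[
\cW=\{(w^a(1+\beta),\,b):\ \delta\le\beta\le2\delta,\ \eta\le b\le2\eta\}.
\]
Let $x\in T$ be a large point over $\Omega_H\setminus\cF$. We may replace $x$
by $f^jx$ and conjugate $H$, so we assume the conclusion of
Lemma~\ref{lem:equi}. Then $ux$ lies in a given convex subset of $\cW$ with
probability $\frac14\text{area}+O(n^{-3000})$. In particular, with probability
$\asymp\eta^2\delta$ it has a representative $\alpha\in\cW$.

\begin{prop}\label{prop:single}
For all but a proportion $o(1)$ of these $u$, some element of $\Gamma$ fixes
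$u\cF$ pointwise and takes $\alpha$ to $\alpha^S$, where $S=H_\alpha\cdot0$.
\end{prop}

\begin{proof}
The return $0$ of $\alpha$ has depth $d\asymp\eta^2$. The return $w$ is later
and has depth $\ell\beta(1+o(1))$. Put $r_0=4\ell\delta\asymp n^{-95}$. Let
$\cO\subset T$ be the preimage of $Gx\cup\cF$, so $|\cO|\le n^2$. A
\emph{copy} is a return $\omega$ of a lift $y$ of a point of $u\cO$ such that
$y-\omega\in E\alpha$. Points of $u\cF$ have no copies, and the copies for
$\alpha$ are $H_\alpha\cdot0$.

\emph{Step 1. For almost all $\alpha$, the only solution of}
\begin{equation}\label{eq:clean}
0\ne w'\in j^{-1}\Lambda,\quad j\le n^5,\quad|Q(w')|\le n^{10},\quad
|Q(\alpha-w')|\le r_0
\end{equation}
\emph{is $w'=w$.}

Since $|Q(w')|\ge n^{-10}$, we have
\[
|1-\alpha^a/w'^a|\cdot|1-\alpha^b/w'^b|\le r_0n^{10}.
\]
One factor is at most $1/2$. That coordinate of $w'$ is then $\asymp\eta$, so
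the other is $\gg n^{-10}/\eta$ and the other factor is $1+o(1)$. Thus the
small factor is $O(r_0n^{10})$. If it is the first, then
$Q(w'-w)\ll r_0n^{20}=o(j^{-2})$, and $w'=w$. If it is the second, there are
$O(n^{25})$ possibilities for $w'$. Each confines $\alpha$ to a strip of
relative width $O(r_0n^{10})$, and we discard these strips.

\emph{Step 2. For almost all $u$ the following holds. Let $\omega$ be a return
of a point of $u\cO$, with depth $d'$ such that $|d'/d-1|\le n^{-90}$. Suppose
that point has another return $\omega'$, of depth at most $r_0$, with
$|Q(\omega'-\omega)|\le n^{10}$. Then $\omega$ is a copy.}

Translate by $-\omega$ and apply a power of $f$. We obtain $x'\in\cO$ such that
$ux'$ has a representative $\alpha'$ with
\[
|\alpha'|\ll\eta,\qquad\big|\,|Q(\alpha')/Q(\alpha)|-1\big|\le n^{-90}.
\]
For fixed $x'$, let $\cE(x')$ be the event that such $\alpha\in\cW$ and
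$\alpha'$ exist. Discard all the events of probability less than
$n^{-3}\eta^2\delta$. This removes a proportion $O(1/n)$.

Consider a remaining $x'$. Let $M'$ be the order of $(x,x')$ in $T^2$, and let
$L'=\Z(x,x')+(2\Lambda)^2\subset\R^4$. The event supplies
$\gg n^{-4}\eta^2\delta M'$ points $(\alpha,\alpha')$ of $L'$ in a ball of
radius $O(\eta)$. If they spanned three dimensions, the unit ball would contain
$\gg\eta^{-3}$ disjoint $L'$-translates of this set. That is impossible, since
it contains only $O(M')$ points of $L'$. The $\alpha$ that occur are not
collinear, by equidistribution. Hence $\alpha'=R\alpha$ on all of $\cE(x')$,
for a linear map $R$.

The lattice $\{v:(v,Rv)\in L'\}$ has $\gg n^{-4}\eta^2\delta M'$ non-collinear
points in $\cW$, so its covolume is $\ll n^4/M'$. It contains
$2(\Lambda\cap R^{-1}\Lambda)$ with index at most $M'$. So $jR$ is integral for
some positive integer $j\ll n^4$.

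By equidistribution again, three of the $\alpha$ have mutual angles
$\gg n^{-3}$ and the same sign of $Q(\alpha')/Q(\alpha)$. For that sign, the
form $Q\circ R\mp Q$ has coefficients $O(n^{-84})$. They lie in $j^{-2}\Z$, so
$Q\circ R=\pm Q$. In particular $jR^{-1}$ is integral too. The other return,
transported by $R^{-1}$, is now a solution of \eqref{eq:clean}. By Step 1 it
equals $w$. Hence $Rw\in\Lambda$.

Any two vectors of $\Lambda$ with $|Q|=\ell$ are $E$-equivalent. Indeed, each
begins a basis in which $\pm Q=\ell X^2+BXY+CY^2$, and the discriminant
determines $B$ up to sign modulo $2\ell$. So $eRw=w$ for some $e\in E$. Then
$eR$ is either the identity or the $Q$-orthogonal reflection fixing $w$. Since
$\ell\nmid B$, that reflection has denominator $\ell>j$. So $R\in E$, and
$\omega$ is a copy.

\emph{Step 3. The commutator.}

At most $n^2$ small numbers occur as depths for points of $u\cO$. Choose
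$r_1\in[3\ell\delta,r_0]$ at relative distance $\gg n^{-2}$ from all of them.
Then $F_{r_1}$ flips the set $S_0$ of returns of depth less than $r_1$.

For $\alpha$, the next element of $S_0$ after $0$ is $w$, by \eqref{eq:three}.
The previous one has $|Q|>n^{10}$, by Step 1. By \eqref{eq:flip}, $F_{r_1}$
multiplies the depth of the return $0$, and so of every copy, by
$1-2\beta(1+o(1))$.

Choose $r_2\in[(1-\delta)d,(1-\delta/2)d]$ at relative distance
$\gg\delta n^{-2}$ from all depths for $u\cO$ and for $F_{r_1}(u\cO)$. Let
$S_1$ and $S_2$ be the sets of returns of depth less than $r_2$ before and
after applying $F_{r_1}$. Every copy lies in $S_1\triangle S_2$. Conversely, a
return in $S_1\triangle S_2$ has depth $d(1+O(r_0))$, and this depth undergoes
a relative change $\gg\delta n^{-2}$. By Lemma~\ref{lem:flip}(1) it has
$q\ll\ell n^2$, so by Step 2 it is a copy.

Now apply $F_{r_2},F_{r_1},F_{r_2},F_{r_1}$ in this order. Flips in $S_0$
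change depths by factors $1+O(r_0)$, and flips in $S_1\cup S_2$ change them by
factors $1+O(\eta^2)$. So each radius is admissible when it is used, and the
sets flipped are $S_1,S_0,S_2,S_0$. The net effect is to flip
$S_1\triangle S_2$.
\end{proof}

\subsection{Lower bound on the orbit of a large point}

\begin{prop}\label{prop:dense}
Let $x\in\cC$ be a large point over $\Omega_H\setminus\cF$. Its
$\Gamma_\cF$-orbit contains a large point of $\cC^*$, and $\Delta^{1-o(1)}$
points of $\cC$.
\end{prop}

\begin{proof}
We keep the notation above, with $M$ the order of $x$ and $L=\Z x+2\Lambda$.
The flip in Proposition~\ref{prop:single} is a linear map $\Phi$ of $\alpha$.
In the cyclic case, choose the sign of $h$ so that $\cC=\cC_+$. Summing
\eqref{eq:flip} gives
\[
\Phi=(1-h)(1+h)^{-1}=2(1+h)^{-1}-1 .
\]
In the dihedral case, each reflection in $H_\alpha$ reverses time about some
instant. Let $\sigma$ and $\tau$ be those just before and just after the return
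$0$. After discarding a line, and keeping the likelier of at most two sectors
of $\cW$, their linear parts do not depend on $\alpha$. By equivariance the
flip is fixed by $\sigma$ and by $\vartheta_0\tau\vartheta_0$. So
$k_\sigma\Phi=k_\sigma$ and $k_\tau\Phi=-k_\tau$.

In both cases, by \eqref{eq:cyclo}, the orbit $\Gamma_\cF x$ contains the
points
\[
y(u)=u^{-1}\Phi\alpha\in\pm\cC^* .
\]
The lattice $\Lambda_1=2\Lambda\cap\Phi^{-1}(2\Lambda)$ has covolume
$\asymp\Delta$. Let $m$ be the exponent of $L/\Lambda_1$. Then $m\ll\Delta$. In
the dihedral case this holds because $4\det(k_\sigma,k_\tau)$ kills the group.
In the cyclic case $L$ and $\Phi L$ lie in $(h-h^{-1})^{-1}\Lambda$, and
$h-h^{-1}$ is an integer of size $\asymp\Delta$ times one of finitely many
integral matrices.

We discard two more sets of $\alpha$. Put $X=\eta^2\delta M$, so that there are
$\gg X/\log n$ generators in $\cW$. First, only $O(X/n)$ points of $L\cap\cW$
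are divisible in $L$ by an integer exceeding $n^{101}$. Second, for a
surjection $\phi:L\to\Z/k$ with $k=e^{O(n)}$,
\[
\sum_{\alpha\in L\cap\cW}\log\gcd(\phi(\alpha),k)
\ll\sum_{p^i\mid k}\Big(\frac X{p^i}+M^{1/2}\Big)\log p\ll X\log n .
\]
So almost all generators have $\gcd(\phi(\alpha),k)\le\exp(\log^3n)$. Apply
this to the largest cyclic quotients of $L/\Lambda_1$ and of the image of
$\Phi L$ in $T$. We may then assume that the orders of $\alpha$ and
$\Phi\alpha$ in these groups equal the exponents, up to factors
$\Delta^{o(1)}$.

Suppose $y(u)=y(u')$, and let $\alpha'$ correspond to $u'$. Then
$(\alpha',\Phi\alpha')$ is a multiple of $(\alpha,\Phi\alpha)$ in $T^2$, so
$\alpha'\in\Z\alpha+\Lambda_1$. This lattice has covolume $\gg\Delta/m\gg1$,
whereas $\det(\alpha,\alpha')\ll\eta^2$. So $\alpha'$ is parallel to $\alpha$,
which leaves at most $n^{101}$ choices. Each choice accounts for a set of $u'$
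of probability at most $\Delta^{o(1)}/m$. Therefore $y(u)$ takes at least
$m\Delta^{-o(1)}$ values.

In the dihedral case $2\Lambda/\Lambda_1$ is cyclic. So $m\asymp\Delta$ and
$y(u)$ is large. Repeating the argument from $y(u)$ finishes this case.

In the cyclic case let $e_\pm$ be the exponent of
$(1\mp h)^{-1}\Lambda/\Lambda$, so $e_\pm\gg\Delta^{1/2}$. These two groups
generate a subgroup of bounded index in $(1-h^2)^{-1}\Lambda/\Lambda$, which
has order $\asymp\Delta^2$. Hence $\mathrm{lcm}(e_+,e_-)\gg\Delta$. The order
of $y(u)$ divides $2e_-$ with cofactor $\Delta^{o(1)}$, so $y(u)$ is large.
Repeat the argument from $y(u)$. The new exponent $m$ is divisible by the order
of $y(u)$, and $e_+\mid2m$. So now $m\ge\Delta^{1-o(1)}$, as required.
\end{proof}

\subsection{Joining two large sets}

From now on $u$ is uniform among the units that are $1$ modulo $4$. We need the
estimate
\begin{equation}\label{eq:avoid}
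\mathrm{Prob}\big(\text{some point of $u\cF$ has a return of depth $\le r$}\big)
\ll n^3\sqrt r .
\end{equation}
To see it, note that a subgroup of $T$ of order $M$ has $O(sM)$ nonzero points
within distance $s$ of $0$. Indeed, one such point yields $\gg1/s$ disjoint
translates of that ball. Apply this with $s\asymp\sqrt r$ to the group
generated by each of the at most $n^2$ points over $\cF$.

\begin{prop}\label{prop:mix}
Let $B,B'\subset\cC$ lie over $\Omega_H$, each with at least $\Delta^{0.999}$
elements. Some element of $\Gamma_\cF$ takes a point of $B$ to a point of $B'$.
\end{prop}

\begin{proof}
Let $A$ be the subgroup of which $\cC$ is a translate. In the cyclic case, with
$\cC=\cC_+$, put $z=(1-h^{-1})^{-1}$. In the dihedral case, normalize as in
\eqref{eq:mirrors} with $\sigma$ the earlier reflection, and let $z$ be the
projection to $\ker k_\sigma$ along $\ker k_\tau$. In both cases $2z\Lambda$
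maps onto $A$, and
\[
zw=(w^a,0)+O(|w|/\Delta).
\]
The lattice over $A$ has shortest vector $\gg\Delta^{-1/2}$, and its dual has
shortest vector $\gg\Delta^{1/2}$. So for $0\ne k\in\Z^2$, the character
$\chi_k(x)=e^{\pi ik\cdot x}$ has order $\gg\Delta^{1/2}/|k|$ on $A$.

Put $Y=\Delta^{1/100}$, and now let $\eta=Y^{-4}$. Let $\psi\ge0$ be a smooth
function on $T$ of mean $1$, supported in $|x|\le\eta$, with $\psi\ll\eta^{-2}$
and $\hat\psi(k)\ll(1+\eta|k|)^{-10}$. Let $\alpha$ be uniform in $\cC$, and
let $w\in\Z^2$ have entries uniform in $[1,Y]$. Consider
\[
I=\EE\ \psi(\alpha-zw)\,1_B(u^{-1}\alpha)\,1_{B'}\big(u^{-1}(\alpha-2zw)\big).
\]

\emph{Step 1. Most triples $(\alpha,w,u)$ come from a loop.}

On the support of $\psi$, lift $\alpha$ to $(w^a+a',b')$ with $a',b'\ll\eta$.
The returns $0$ and $w$ have depth at most $r/2$, where $r=CY^{-3}$ for a
suitable constant $C$. Discard the $\alpha$ with $\min(|a'|,|b'|)<\eta/Y$,
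which contribute $O(1/Y)$ to $I$. The two returns then have times $j$ of
opposite signs, with $\lambda^{|j|}\ll Y^3$. Since $Q(w)\ll Y^2$, there is no
return of depth at most $2r$ between them, by \eqref{eq:three}.

Any other return of depth at most $2r$ is $H_\alpha$-equivalent to a return
$\omega$ whose time is near an integer $j$ with
$\lambda^{|j|}\ll\Delta^{1/2}$. Suppose $\omega$ is later than $w$; the case
where it is earlier than $0$ is symmetric. By \eqref{eq:two}, $\omega-w$ lies
in a centred rectangle with sides $O(\eta)$ and $O(\sqrt r\lambda^j)$. This
gives $O(\eta\sqrt r\lambda^j)$ choices. Each confines $\alpha$ to a rectangle
with sides $O(\sqrt r\lambda^{-j})$ and $O(\eta)$ inside the support. Such a
rectangle contains
\[
\ll\eta\sqrt r\lambda^{-j}\Delta+\eta\Delta^{1/2}\ll\eta\lambda^{-j}\Delta
\]
points of $\cC$. Summing over $j$, these $\alpha$ contribute $O(n\sqrt r)$ to
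$I$.

For the remaining $\alpha$, the loop $F_r$ flips exactly $H_\alpha\{0,w\}$. The
result is $\alpha-2zw$. In the cyclic case this follows by summing
\eqref{eq:flip}. In the dihedral case the mirror of $\sigma$ is unchanged, and
that of $\tau$ is moved by $\vartheta_0\vartheta_w$, which is translation by
$-2w$. By \eqref{eq:avoid} we may also require that $F_r$ fix $u\cF$, at a cost
$O(n^3\sqrt r)$. Then $u^{-1}F_ru$ is the element we want. The total discarded
is $O(1/Y)$, so it suffices to prove $I\gg\Delta^{-0.002}$.

\emph{Step 2. Evaluation of $I$.}

Expand $\psi$ in its Fourier series, substitute $\alpha=ux$, and replace $u$ by
its inverse. With $\zeta=2zw$, the term of frequency $k$ is the average over
$w$ of $\hat\psi(k)\chi_k(-zw)I_k$, where
\[
I_k=\EE_{x\in\cC,\,u}\ \chi_k(u^{-1}x)\,1_B(x)\,1_{B'}(x-u\zeta).
\]

First let $k=0$. If $\chi$ is a nontrivial character of $A$, then
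$\chi(2zw)=e^{2\pi i\theta\cdot w}$ with $\theta\ne0$ in $(\Q/\Z)^2$. The
probability that $u\theta$ is within $Y^{-1/2}$ of $0$ is $O(Y^{-1/2}\log n)$.
Summing a geometric series in $w$ for the other $u$, we get
$\EE_{w,u}\chi(u\zeta)\ll Y^{-1/2}\log n$. By Parseval's identity,
\[
\EE_wI_0=|B||B'|/|\cC|^2+O(Y^{-1/2}\log n).
\]

For $k\ne0$ we use Kloosterman's fourth moment argument. Let $m\ll\Delta$ be a
multiple of $4$ killing $\cC$, and let $q\mid m$ be the order of $\chi_k$ on
$A$. Write $x=x_0+s\zeta$ and $u=s-s'$, with $x_0\in\cC$ and $s,s'\in\Z/m$
uniform. The restriction on $u$ costs a factor $O(\log n)$. Two applications of
the Cauchy--Schwarz inequality duplicate $s$ and $s'$ and remove $1_B$ and
$1_{B'}$. They leave four units $u_i$ with $u_1+u_2=u_3+u_4$. The average over
$x_0$ vanishes unless $u_1^{-1}+u_2^{-1}\equiv u_3^{-1}+u_4^{-1}\pmod q$, that
is, unless
\[
(u_1+u_2)(u_3-u_1)(u_3-u_2)\equiv0\pmod q .
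\]
The three linear forms have determinant $2$. So for $(u_1,u_2,u_3)$ uniform in
$(\Z/m)^3$ this has probability at most $\Delta^{o(1)}/q$. Hence
\[
|I_k|\le\Delta^{o(1)}q^{-1/4}\le|k|^{1/4}\Delta^{-1/8+o(1)}.
\]
The nonzero frequencies therefore contribute at most
$\eta^{-9/4}\Delta^{-1/8+o(1)}\ll\Delta^{-0.03}$. Altogether
$I=|B||B'|/|\cC|^2+O(\Delta^{-0.004})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trans}}

By Propositions~\ref{prop:dense} and~\ref{prop:mix}, the large points of a
coset $\cC$ over $\Omega_H\setminus\cF$ lie in a single $\Gamma_\cF$-orbit.
This orbit is the same for $\pm\cC$ and $\pm\cC^*$. We claim it is the same for
all cosets. Only the dihedral case remains.

A generator of $H$ is then an orientation reversing involution of the sphere
$\Sigma$, so its fixed set is a circle. The circle is covered by images of
mirrors, and distinct images can meet only at singular points. Hence it
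suffices to compare two cosets $\cC,\cC'$ that have the same $\tau$-mirror, and
whose $\sigma$-mirrors cross at a point of $\Lambda$. After a translation these
are the mirrors of linear reflections $\sigma$ and $-\sigma$.

Choose the $\tau$-mirror with $0<c_\tau\le2$. Apply a power of $f$ to make
$k_\tau$ bounded, and suppose by symmetry that $\sigma$ is the earlier
reflection. Then $w=\tau(0)$ is bounded and nonzero, and $\tau$ fixes
$(w^a,0)$. By \eqref{eq:mirrors}, the mirrors of $\sigma$ and $\tau$ meet at a
point $\alpha=(w^a,0)+O(\Delta^{-2})$. Its returns
$\langle\sigma,\tau\rangle\cdot0$ have depth $O(\Delta^{-2})$. By
\eqref{eq:three}, all its other returns have depth $\gg1$.

An element of $H_\alpha$ permutes the former returns and preserves adjacency.
After composing with an element of $\langle\sigma,\tau\rangle$, it fixes $0$,
$w$ and $\alpha$, so it is trivial. Thus $\alpha\in\Omega_H$. The loop
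$F_{1/\Delta}$ takes $\alpha$ to the point $\alpha'\in\cC'$ fixed by $-\sigma$
and $\tau$. Both points have order $\gg\Delta$, since $Q$ takes a nonzero value
$O(\Delta^{-2})$ on each. By \eqref{eq:avoid}, choose $u$ so that $u\cF$ has no
return of depth at most $2/\Delta$. Then $u^{-1}F_{1/\Delta}u$ lies in
$\Gamma_\cF$. It joins $u^{-1}\alpha\in\cC$ to $u^{-1}\alpha'\in\cC'$, and both
are large points outside $\cF$. This proves the claim.

So for every allowed $\cF$, each large point of $\Omega_H\setminus\cF$ has a
$\Gamma_\cF$-orbit of size greater than $|\Omega_H|/2$. Let
$x\in\Omega_H\setminus\cF$ be arbitrary. By Lemma~\ref{lem:small}, $\theta x$
is large for some $\theta\in\Gamma$. Applying the last statement to
$\theta\cF$ and conjugating back gives $|\Gamma_\cF x|>|\Omega_H|/2$. Hence
there is only one orbit. \qed

\section{Proof of Theorem \ref{thm:main}}

By a \emph{transposition} or a \emph{$3$-cycle} in $A_H$ we mean one on points
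of distinct $C_H$-orbits, extended equivariantly. Let $r_H\ge7$. Each $3$-cycle
lies in a copy of the alternating group of degree $5$, hence in $A_H'$. The
$3$-cycles generate the alternating group on a transversal, and all elements
$(c,c^{-1},1,\dots,1)$ of $C_H^{r_H}$. So they generate $A_H'$, which is
therefore perfect. As $C_H$ is solvable, the only simple quotient of $A_H'$ is
the alternating group of degree $r_H$.

\begin{lem}\label{lem:one}
If $n=[G:H]$ is large, the image of $\Gamma$ in $A_H$ contains $A_H'$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:trans}, $\Gamma$ is transitive on $k$-tuples of points in
distinct $C_H$-orbits, for $k\le\sqrt n$. A finite $6$-transitive group
contains the alternating group \cite[\S7.3]{DM}, and this applies to the action
on the $r_H$ orbits.

Since $|C_H|\le n$, there is an odd prime $q\ll\log n$ not dividing $|C_H|$.
Take an element inducing a $q$-cycle on the orbits, and let $\gamma$ be its
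$|C_H|$-th power. Then $\gamma$ permutes $q$ orbits cyclically and fixes all
other points of $\Omega_H$. Let $x_1$ lie in one of these orbits. Choose
$\theta\in\Gamma$ fixing the other $q-1$ orbits pointwise and taking $x_1$ to a
point $x_0$ outside all $q$. On $\Omega_H$ we have
\[
\theta\gamma\theta^{-1}\gamma^{-1}
=(x_0\ x_1)\,\gamma\,(x_0\ x_1)\,\gamma^{-1}=(x_0\ x_1)(x_0\ \ \gamma x_1).
\]
This is a $3$-cycle. By transitivity on triples we obtain all of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take finitely many non-conjugate stabilizers of large index. Let $\Gamma'$ be
the commutator subgroup of the image of $\Gamma$ in the product of their groups
$A_H$. By Lemma~\ref{lem:one} it projects onto each $A_H'$.

Suppose it does not project onto $A_H'\times A_K'$, where $[G:K]\le[G:H]$. By
Goursat's lemma $r_H=r_K$, and the image in the product of the two alternating
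groups is the graph of an automorphism. After relabelling it is the diagonal.
Since $\Gamma$ normalizes the diagonal, it acts in the same way on both sets of
orbits. So the stabilizer of a point of $\Omega_K$ preserves a $C_H$-orbit in
$\Omega_H$. This contradicts Theorem~\ref{thm:trans}.

A subgroup of a finite product of perfect groups that projects onto every pair
of factors is the whole product \cite[Lemma 5.2.2]{Ribet}. By compactness, the
projection of $\Gamma$ to all the factors of large index contains
$\prod A_H'$. The subgroup of $\Gamma$ fixing the finitely many other periodic
points is open. Its image contains an open subgroup of this product, hence the
product of all but finitely many factors. Enlarging $n_0$ completes the proof.
\end{proof}

\section{Cycles over finite fields}

\subsection{Reduction modulo $p$}

Let $\Per_n$ be the set of points of $\Per$ of $f$-period at most $n$. It is
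$G$-invariant and has $e^{O(n)}$ elements. Choose an integer $s=e^{O(n)}$ such
that $x+sy+s^2z$ separates them, and put
\[
\Psi(\kappa,Z)=\prod_{(x,y,z)\in\Per_n}(Z-x-sy-s^2z).
\]
By Lemma~\ref{lem:bounded}, $\Psi\in\Z[\kappa,Z]$. Applying that lemma at
$\kappa=\infty$ and on the circle $|\kappa|=1$ shows that $\Psi$ has degree and
logarithmic height $e^{O(n)}$. Put
$\mathcal D=(\kappa^2-4)\,\mathrm{disc}_Z\Psi$. Call $p$ \emph{good for $n$}
if $p>|\Per_n|$, and $p$ divides neither the leading coefficient of
$\mathcal D$ nor the discriminant of its squarefree part. Only $e^{O(n)}$
primes are not good.

Let $p$ be good. Then $\Psi=0$ is a finite \'etale cover, of degree less than
$p$, of the complement in $\mathbf P^1_{\Z_p}$ of a divisor \'etale over
$\Z_p$. Such a cover is tame and has the same geometric monodromy group on both
fibres \cite[Expos\'e XIII]{SGA}. Where $\mathcal D\ne0$, the fixed scheme of
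$f^m$ is finite and locally cut out by two equations in a smooth family of
surfaces. So each of its components dominates the base. It follows that for
$\kappa\in\FF_p$ with $\mathcal D(\kappa)\ne0$, reduction is a $G$-equivariant
bijection from $\Per_n$ to the points of $f$-period at most $n$ in
$\X_\kappa(\overline\FF_p)$.

For $n_0\le[G:H]\le n$, let $Z_H$ be the number of $G$-orbits of type $H$ in
$\X_\kappa(\FF_p)$. It counts the $C_H$-orbits in $\Omega_H$ that Frobenius
fixes pointwise. The group $A_H'$ is transitive on $j$-tuples in distinct
orbits for $j\le r_H-2$. So by Theorem~\ref{thm:main}, the curve parametrizing
a $j_H$-tuple of this kind for each $H$ is geometrically irreducible. If
$\sum j_H=J$, its degree and genus are $e^{O(Jn)}$, by tameness. Weil's bound
gives the falling factorial moments
\begin{equation}\label{eq:moments}
\EE_\kappa\prod_H(Z_H)_{j_H}
=\prod_H|C_H|^{-j_H}+O\big(e^{O(Jn)}p^{-1/2}\big),\qquad j_H\le r_H-2 .
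\end{equation}
The main terms are those of independent Poisson variables of means $1/|C_H|$.
Note that $1/|C_H|$ is the sum of $1/[G:K]$ over the conjugates $K$ of $H$.

\subsection{Proof of Theorem \ref{thm:poisson}}

Here $g=\varepsilon^{\pm1}$. Fix $n$ large in terms of $m_1$, and let
$p\to\infty$. By Chebotarev's theorem for function fields, Frobenius
equidistributes in a coset of the geometric monodromy group. Condition on its
coset modulo $\prod A_H'$. The $Z_H$ are then independent, and the first
$r_H-2$ factorial moments of $Z_H$ are those of $\Po(1/|C_H|)$. By the
Bonferroni inequalities, the two laws differ in total variation by
$O(2^{r_H}/(r_H-2)!)$. Since $r_H$ is exponential in $[G:H]$, the sum of these
errors over $[G:H]\ge m_0$ is less than $e^{-m_0}$.

It remains to list the stabilizers that give $m$-cycles on $\Y_\kappa(\FF_p)$,
using \S\ref{sec:stab}. There are four cyclic subgroups of $G$ mapping
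isomorphically onto $\langle g^m\rangle$. If $\overline E$ is cyclic, they have
index $4m$ and each $G$-orbit gives one $m$-cycle. This yields $\Po(1/m)$. If
$\overline E$ is dihedral, they have index $8m$ and each $G$-orbit gives two
$m$-cycles. This yields $2\,\Po(\frac1{2m})$.

In the second case put $\sigma_i=g^i\sigma_0$. Its conjugacy class depends only
on the parity of $i$, and we extend $\nu_i$ periodically. The lift of
$\sigma_i$ with translation part $v\in\Lambda/2\Lambda$ has a mirror exactly
when $v$ is represented by an integral vector in
$\ker(\sigma_i-1)\cup\ker(\sigma_i+1)$ and $\det\sigma_i=-1$. There are $\nu_i$
such lifts. So $\nu_i\nu_{i+m}$ stabilizers lie over
$\langle\sigma_i,\sigma_{i+m}\rangle$. They have index $4m$, and each $G$-orbit
gives one $m$-cycle. The total mean is
\[
\sum_{i\bmod m}\frac{\nu_i\nu_{i+m}}{4m}=\mu_m ,
\]
as claimed. \qed

\subsection{Proof of Theorem \ref{thm:dichotomy}}

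For $p\in[X,2X]$ take $n=\lfloor c_0\log X\rfloor$ with $c_0$ small. All but
$O(X^{1/2})$ of these primes are good, and for $J\le4$ the error in
\eqref{eq:moments} is $O(p^{-1/4})$.

A $G$-orbit of size $k$ consists of boundedly many $g$-cycles, each of length
$\asymp k$, both in $\X_\kappa$ and in $\Y_\kappa$. So it suffices to estimate
the sum of $Z_H$ over $n_0\le[G:H]\le n'$, where $n'\le n$ and
$n'\asymp\log p$. By \eqref{eq:moments}, its mean and its variance both equal
$\sum1/|C_H|+o(1)$. By the list above, applied to $\varepsilon$, the cyclic
stabilizers contribute $\asymp\log n'$. The dihedral ones contribute
$\asymp n'$ if $g$ is ambiguous, and do not occur otherwise. Chebyshev's
inequality gives the first assertion.

Now let $g$ be ambiguous, and let $\sigma\in G$ be the image of a reflection.
For primes $q$ with $n_0\le8q\le n$, put
$H_q=\langle\sigma,\varepsilon^q\sigma\varepsilon^{-q}\rangle$. This group has
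index $8q$, and $|C_{H_q}|\le8$. Its points have $\varepsilon$-period $2q$ in
$\Y_\kappa$. The variables
\[
Z_{H_q}-\binom{Z_{H_q}}2\ \le\ 1_{Z_{H_q}\ge1}
\]
have means at least $1/10$, bounded variances, and covariances $O(p^{-1/4})$,
by \eqref{eq:moments}. So for all but $o(p)$ values of $\kappa$, the order of
$\varepsilon$ on $\Y_\kappa(\FF_p)$ has $\gg\log p/\log\log p$ distinct prime
factors. It is therefore at least a fixed power of $p$. The same then holds for
the fixed power $g$ of $\varepsilon$, on both $\Y_\kappa(\FF_p)$ and
$\X_\kappa(\FF_p)$. \qed

\end{document}
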